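\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\GG{{\mathbb G}}
\def\PP{{\bf P}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\bJ{\overline{\mathcal J}}
\def\ch{{\rm ch}}
\def\Cat{{\rm Cat}}
\def\Hom{{\rm Hom}}
\def\Ext{{\rm Ext}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\begin{document}

\title[The Universal Jacobian of Plane Curves]
{All Cycle Relations on the Universal Jacobian of Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational Chow ring of the universal Jacobian over the space of
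smooth plane curves of degree $d$. It is generated by the Beauville components of
the curve, and all relations follow from those of Herbaut and van der
Geer--Kouvidakis by means of Polishchuk's operator. The Beauville bigrading is
counted by the $q,t$-Catalan polynomial of index $d-1$, which therefore bounds the
tautological ring of every smooth plane curve. An appendix identifies the relations
with conditions of regularity on the punctual Hilbert scheme.
\end{abstract}

\maketitle

\section{Introduction}

On an abelian variety, multiplication by integers splits the rational Chow groups
into eigenspaces $CH^i=\bigoplus_j CH^i_{(j)}$, where $k^*$ acts on $CH^i_{(j)}$ by
$k^{2i-j}$. This theorem of Beauville \cite{B1} was extended to abelian schemes by
Deninger and Murre \cite{DM}. The decomposition is compatible both with the
intersection product and with the Pontryagin product $\ast$.

A curve $C$ of genus $g$ in its Jacobian thus has components
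$C_{(j)}\in CH^{g-1}_{(j)}$. Modulo algebraic equivalence their Pontryagin monomials
span the tautological ring of \cite{B2}. Two sources of relations among them are
known. Let $R=\QQ[z_0,z_1,\dots]$, where $z_j$ stands for $C_{(j)}$ and has
bidegree $(1,j)$, and put
\begin{align*}
h_{r,j}&=\sum_{a_1+\cdots+a_r=j}(a_1+1)!\cdots(a_r+1)!\;z_{a_1}\cdots z_{a_r},\\
D&=g\,\frac{\partial}{\partial z_0}-\frac12\sum_{a,b\geq0}\binom{a+b+2}{a+1}\,
z_{a+b}\,\frac{\partial^2}{\partial z_a\,\partial z_b}.
\end{align*}
First, a base point free $g^r_e$ on $C$ makes $h_{r,j}$ a relation for $j>e-2r$.
The case $r=1$ is due to Colombo and van Geemen \cite{CvG}. The general case is due to
Herbaut \cite{Herb} and, in this form, to van der Geer and Kouvidakis \cite{GK};
Zagier's appendix to \cite{GK} matches the two forms. Second, Polishchuk \cite{Pol}
showed that $D$ sends relations to relations, and he conjectured that for a very
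general curve $D$ produces all relations from those that hold for reasons of dimension.
For special curves, Moonen \cite{Moo} posed the problem of describing the ring
that the two sources define together. One would also like to know whether
they miss any relations.

We answer both questions for the universal plane curve. We work over $\CC$, and Chow
groups have rational coefficients. Fix $d\geq4$ and put $n=d-1$, $g=\binom n2$. Let $U$
be the space of smooth curves of degree $d$ in $\PP^2$ and $\cJ\to U$ the
relative Jacobian. The components $C_{(j)}\in CH(\cJ)$ are taken with $1/d$ times the
hyperplane class as base point. Curves of degree $a\leq d-3$ cut out a linear system
of degree $ad$ and dimension $\rho_a=a(a+3)/2$, and imposing points gives a
$g^r_{ad-\rho_a+r}$ for each $r\leq\rho_a$. Accordingly, let $I_d\subset R$ be the
smallest $D$-stable ideal containing the monomials of degree $\geq g$ other than $z_0^g$
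and the polynomials
$$
h_{r,j}\qquad\text{with}\quad 1\leq r\leq\rho_a,\quad j>ad-\rho_a-r
\quad\text{for some } 1\leq a\leq d-3. \eqno(1)
$$
Let $\Cat_n(q,t)$ be the $q,t$-Catalan polynomial of Garsia and Haiman \cite{GH}.
By \cite{H2} it is the Hilbert series of the alternating part of the quotient of
$\CC[x_1,y_1,\dots,x_n,y_n]$ by the $S_n$-invariants of positive degree.

\begin{theorem}\label{Main}
The map $z_j\mapsto C_{(j)}$ induces an isomorphism of rings
$$R/I_d\;\cong\;(CH(\cJ),\ast).$$
Moreover
$$
\sum_{i,j}\dim CH^i_{(j)}(\cJ)\;q^{g-i}\,t^{i-j}=\Cat_{d-1}(q,t),
$$
so that $\dim CH(\cJ)$ is the Catalan number $\frac1d\binom{2d-2}{d-1}$.
\end{theorem}

That there are no further relations is deduced from a second result. For coprime
integers $m,n\geq2$ let $B$ be the affine space of the curves
$$
y^n-x^m+\sum_{an+bm<mn}c_{ab}\,x^ay^b=0,
$$
each completed by one smooth point $\infty$. Let $\bJ\to B$ be the relative
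compactified Jacobian, $\cJ^\circ\subset\bJ$ its part over the smooth curves,
and $\overline J_0$ its fibre over $y^n=x^m$.

\begin{theorem}\label{Cusp}
The restriction maps
$$
CH(\cJ^\circ)\longleftarrow CH(\bJ)\longrightarrow H^*(\overline J_0,\QQ)
$$
are isomorphisms of rings of dimension $\frac1{m+n}\binom{m+n}n$.
\end{theorem}

The new assertion here concerns the left arrow: removing all singular fibres creates
no relation. The ring on the right was described by Oblomkov and Yun \cite{OY}. The
closest earlier computation of the Chow ring of a universal Jacobian is Larson's
\cite{Lar}, over the hyperelliptic locus. There the components $C_{(j)}$ with $j>0$
play no role.

Theorem \ref{Main} concerns relations that hold over all of $U$. For a single plane
curve it gives an upper bound (Corollary \ref{Single}). We expect this bound to be
attained, even modulo algebraic equivalence, by the very general plane curve, but we
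can show this only for $d\leq5$, using Voisin's theorem \cite{Voi} that $C_{(d-3)}$ is
not algebraically trivial. Nor do we prove Polishchuk's conjecture.

\section{Preliminaries}

Let $\pi:\cC\to U$ be the universal curve. We keep the letter $\pi$ for its base
changes, and products of $U$-schemes are taken over $U$. Since $U$ is the complement
of a hypersurface in a projective space, $CH(U)=\QQ$. Let $H$ be the hyperplane
class of $\PP^2$, let $K$ be the relative canonical class, and put $o=H/d\in CH^1(\cC)$.
This class behaves like a section with trivial normal bundle:
$$
o^2=0,\qquad K=(2g-2)\,o,\qquad o\cdot\alpha=o\cdot\pi^*\pi_*(o\cdot\alpha)\eqno(2)
$$
for every smooth variety $X$ over $U$ and every $\alpha\in CH(\cC\times X)$. Indeed,
the normal sequence gives $(1+H)^3=(1-K)(1+dH)$ on $\cC$, whence $K=(d-3)H$ and
$(d^2-3d+3)H^2=0$. If $i$ is the embedding of $\cC\times X$ in the trivial
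$\PP^2$-bundle over $X$, then $i_*\alpha=\pi_*(\alpha)H^2+\pi_*(H\alpha)H$, and the last
formula follows from $i^*i_*\alpha=dH\alpha$. In particular, on a power of $\cC$
the diagonals satisfy $o_i\Delta_{ik}=o_io_k$.

Define $\iota:\cC\to\cJ$ by $x\mapsto\cO(dx-H)$. Let $P$ be the pull back to
$\cC\times\cJ$ of the rigidified Poincar\'e bundle, where $\cJ$ is identified with its
dual so that $P$ restricts to $L^{\otimes d}$ on $C\times\{L\}$. Put $\Pi=c_1(P)/d$.
The images under $\iota$ of the points of a line section add up to zero. So the divisor
class $\pi_*(o\,\Pi)$ vanishes on the generic fibre, and therefore on $\cJ$. By (2)
we get
$$
o\cdot\Pi=0.\eqno(3)
$$

The Fourier transform $\Phi$ is a bijection of $CH(\cJ)$ which turns $\ast$ into the
intersection product and maps $CH^i_{(j)}$ onto $CH^{g-i+j}_{(j)}$; see \cite{DM}. We set
$$
p_k=\frac{\pi_*(\Pi^{k+1})}{(k+1)!}\in CH^k_{(k-1)}(\cJ),\qquad
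C_{(j)}=\Phi^{-1}(p_{j+1}),\qquad \theta=-p_1 .
$$
For $k\in d\ZZ$ let $\iota_k=(k/d)\,\iota$. Then
$\Phi(\iota_{k*}\alpha)=\pi_*(\alpha\,e^{k\Pi})$. Using $\pi_*1=\pi_*\Pi=0$ and (3) we find
$$
\iota_{k*}[\cC]=X_k:=\sum_{j\geq0}k^{j+2}\,C_{(j)},\qquad \iota_{k*}\,o=[0],\eqno(4)
$$
where $[0]$, the class of the zero section, is the unit for $\ast$.

We also need moduli of sheaves, for which we refer to \cite{HL}. Let $S$ be a smooth
projective rational surface, $L$ a divisor class, and $\Lambda\subset|L|$ an open set of
integral curves. For any polarization, semistable sheaves of pure dimension one with
$c_1=L$ and $\chi=1$ are stable. They have a projective moduli space $M$, which carries a
universal sheaf. The part $M_\Lambda$ with support in $\Lambda$ is open, and it is the
relative compactified Jacobian. On $S\times M_\Lambda$ a universal sheaf $\FF$ has a resolution
$$
0\longrightarrow\cE_1\stackrel{A}{\longrightarrow}\cE_0\longrightarrow\FF\longrightarrow0
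\eqno(5)
$$
by vector bundles of the same rank $\ell$, and $\det A$ is the equation of the curve.
We write $R\Gamma$ for the derived push forward along $S$. The class of the diagonal
in $K(S\times S)$ is of the form $\sum E_i\boxtimes E_i'$, so that in $K$-theory
$$
\FF=\sum_i E_i\boxtimes R\Gamma(\FF\otimes E_i').\eqno(6)
$$

\section{The Proof}

We shall show that $CH(\cJ)$ is a quotient of $R/I_d$ and that it surjects onto the ring
of Theorem \ref{Cusp} with $(m,n)=(d,d-1)$. The appendix, which is independent of this
section, bounds the dimension of $R/I_d$.

\begin{proposition}\label{Onto}
The homomorphism $R\to(CH(\cJ),\ast)$ given by $z_j\mapsto C_{(j)}$ is surjective, it
transforms $D$ into intersection with $\theta$, and its kernel contains $I_d$.
\end{proposition}

We first record what this says about one curve. Let $\mu_n$ be the sum of the first
$n$ terms of the sequence $0,1,1,2,2,2,3,\dots$, so that
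$\mu_n\sim\frac{2\sqrt2}3\,n^{3/2}$.

\begin{corollary}\label{Single}
For every smooth plane curve of degree $d$, the bigraded Hilbert series of the
tautological ring is bounded coefficientwise by $\Cat_{d-1}(q,t)$. In particular
$C_{(a_1)}\ast\cdots\ast C_{(a_r)}=0$ whenever $a_1+\cdots+a_r>g-\mu_{d-1}$.
\end{corollary}

\begin{proof}
Restrict to a fibre of $\cJ$ and apply Proposition \ref{Bound} of the appendix. For the
last statement, note that a non-zero alternating polynomial in $n$ points of the plane
involves $n$ distinct monomials in $x,y$, and so has degree at least $\mu_n$.
\end{proof}

Surjectivity rests on the diagonal argument of Ellingsrud--Str{\o}mme \cite{ES} and
Beauville \cite{B3}; see also \cite{Mar}. Later we need a version of it for sheaves
together with a quotient, so we treat both cases at once.

Let $S$, $L$, $\Lambda$ be as above and let $\FF$ be any universal sheaf on
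$S\times M_\Lambda$. Fix $u\in S$ and $\kappa\in\{0,2\}$. Let $Q\to M$ be the projective
scheme of pairs consisting of a sheaf $F$ and a $\kappa$-dimensional quotient $V$ of
$F\otimes\CC_u$, and let $Q_\Lambda$ be its part over $M_\Lambda$. We call a class on
$Q_\Lambda$ \emph{standard} if it is obtained by capping $[Q_\Lambda]$ with a polynomial
in the Chern classes of $V$ and of the $R\Gamma(\FF\otimes E)$, $E\in K(S)$.

\begin{lemma}\label{Diag}
Suppose $K_S\cdot L\leq-3$. Then $M_\Lambda$ is smooth of dimension $L^2+1$. The scheme
$Q_\Lambda$, if not empty, is irreducible of dimension $\delta=L^2+1-\kappa^2$, and every
class in $CH_*(Q_\Lambda)$ is standard.
\end{lemma}

\begin{proof}
Let $(F,V)\in Q$ and $(G,W)\in Q_\Lambda$, and let $G'$ be the kernel of
$G\to W\otimes\CC_u$. As $G'$ is torsion free of rank one on an integral curve and $F$ is
pure, a non-zero map $G'\to F\otimes K_S$ would be injective, with cokernel of finite length.
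This is impossible, since $\chi(G')\geq-1$ and $\chi(F\otimes K_S)\leq-2$. Hence
$\Ext^2(F,G')=0$. For $\kappa=0$ and $F=G$ this gives the assertion on $M_\Lambda$. By (5),
$Q_\Lambda$ is defined by $\kappa\ell$ equations in a Grassmann bundle of relative dimension
$\kappa(\ell-\kappa)$ over $M_\Lambda$. So all its components have dimension $\geq\delta$.

On $Q\times Q_\Lambda$ define a perfect complex $\cK$ by the relative version of the triangle
$$
\cK\longrightarrow R\Hom(F,G)\oplus\Hom(V,W)\longrightarrow R\Hom(F,W\otimes\CC_u).
$$
At each point there is also a triangle $R\Hom(F,G')\to\cK\to\Hom(V,W)$. Thus the fibres of
$\cK$ have cohomology only in degrees $0$ and $1$, and Euler characteristic
$\kappa^2-L^2=1-\delta$. We can therefore represent $\cK$ by a map of vector bundles
$\cK^0\to\cK^1$ whose ranks differ by $\delta-1$. Its kernel at a point consists of the
maps $F\to G$ compatible with the quotients. By stability it is non-zero exactly when
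$(F,V)=(G,W)$.

The components of the locus where such a map is not injective have codimension at
most $\delta$. Fixing the first coordinate, we see that $Q_\Lambda$ has pure dimension
$\delta$. Now let $Y\subset Q_\Lambda$ be a closed subvariety and $\overline Y$ its closure
in $Q$. On $\overline Y\times Q_\Lambda$ the locus is the diagonal copy of $Y$, which has
codimension exactly $\delta$. By the Thom--Porteous formula \cite[Thm.\ 14.4]{Ful}, the class
$c_\delta(\cK^1-\cK^0)\cap[\overline Y\times Q_\Lambda]$ is a positive multiple of the class
of this copy. By (6) it is also a sum of exterior products whose second factors are
standard. Pushing forward along the complete variety $\overline Y$ shows that $[Y]$ is
standard. In particular $CH_\delta(Q_\Lambda)$ is spanned by $[Q_\Lambda]$, so $Q_\Lambda$ is
irreducible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Onto}]
\emph{Surjectivity.} Apply the lemma with $S=\PP^2$, $\Lambda=U$ and $\kappa=0$. Here $M_U$
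parametrizes line bundles of degree $g$, and $\FF$ is a line bundle $\cL$ on
$\cC\times M_U$. Since $\chi=1$, we may normalize it so that $\det R\Gamma(\cL)$ is trivial.
The bundle $\cL^{\otimes d}(-gH)$ defines a finite \'etale map $f:M_U\to\cJ$, and
$c_1(\cL)=f^*\Pi/d+g\,o+\pi^*\lambda$ for some divisor class $\lambda$. By
Grothendieck--Riemann--Roch, (2) and (3),
$$
\ch\,R\Gamma(\cL\otimes E)=
e^{\lambda}\Bigl(\chi_E+{\rm rk}(E)\sum_{k\geq1}d^{-k-1}f^*p_k\Bigr)
$$
with $\chi_E\in\ZZ$. The case $E=\cO$ gives $\lambda=-f^*p_1/d^2$. So $f^*$ maps the
subring generated by the $p_k$ onto $CH(M_U)$. As $f^*$ is injective, the $p_k$ generate
$CH(\cJ)$. Now apply $\Phi^{-1}$.

\emph{The operator.} We repeat in our family a computation of \cite{B2,Pol}. For
$k_1,\dots,k_l\in d\ZZ$ let $\sigma:\cC^l\to\cJ$ be the map $\sum\iota_{k_i}(x_i)$. Up to a
class from $\cC^l$, the pull back of $\Pi$ to $\cC\times\cC^l$ is
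$\sum k_i(\Delta_{0i}-o_0)$, which has degree zero on the fibres. Squaring and using (2), we get
$$
\sigma^*\theta=g\sum_ik_i^2\,o_i-\sum_{i<i'}k_ik_{i'}\,(\Delta_{ii'}-o_i-o_{i'}).
$$
By (4) and the projection formula, $\theta\cdot(X_{k_1}\ast\cdots\ast X_{k_l})$ equals
$$
g\sum_ik_i^2\,X^{(i)}-\sum_{i<i'}k_ik_{i'}\,
(X_{k_i+k_{i'}}-X_{k_i}-X_{k_{i'}})\ast X^{(i,i')},
$$
where $X^{(i)}$ and $X^{(i,i')}$ are the Pontryagin products with the indicated factors
omitted. By the binomial theorem this is the image of
$D\bigl(\prod_i\sum_jk_i^{j+2}z_j\bigr)$. Comparing coefficients of these polynomials in
the $k_i$ proves the claim on $D$. Hence the kernel is $D$-stable.

\emph{The relations.} The monomials of degree $\geq g$ other than $z_0^g$ map to zero,
because $CH^0(\cJ)=CH^0_{(0)}(\cJ)$. For (1) we adapt the method of \cite{GK}, which was
carried over to the Chow ring of a single Jacobian in \cite{Moo}. Fix $a$ and $r$, and put
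$e=ad$, $\rho=\rho_a$ and $l=\rho-r$. Let $\PP^\rho$ be the trivial bundle over $U$ with
fibre $|\cO_{\PP^2}(a)|$, and $\xi$ its hyperplane class. The universal divisor
$E\subset\cC\times\PP^\rho$ has class $e\,o+\xi$. Let $Y\subset\cC^l\times\PP^\rho$ be
defined by requiring successively that $x_i$ lie on the residual divisor
$E-x_1-\cdots-x_{i-1}$. Then
$[Y]=\prod_i(e\,o_i+\xi-\sum_{k<i}\Delta_{ki})$. With $\omega=o_1\cdots o_l$, formula (2)
gives $\omega\cdot[Y]=\omega\,\xi^l$.

On $\cC^l\times\PP^\rho\times\cJ$ consider the $K$-theory class
$v=\pi_!\bigl(P-P(-E+\sum\Delta_{0i})\bigr)$. On $Y\times\cJ$ it is the class of a vector
bundle of rank $e-l$. Therefore
$$
\omega\,\xi^l\,c_N(v)=0\qquad\text{for } N>e-l.\eqno(7)
$$
After multiplication by $\omega$ each $\Delta_{0i}$ may be replaced by $o_0$. So
Grothendieck--Riemann--Roch and (3) give
$$
\omega\cdot\ch(v)=\omega\cdot\Bigl((1-e^{-\xi})\sum_{i\geq2}d^i\,p_{i-1}+\psi(\xi)\Bigr)
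$$
for a polynomial $\psi$ with rational coefficients. Say that a class has weight $i$ if $k^*$
multiplies it by $k^i$. In codimension $i$ the bracket consists of $d^i\xi\,p_{i-1}$, of
weight $i$, and of terms of smaller weight. Now express $c_N(v)$ through
$c(v)=\exp\sum(-1)^{i-1}(i-1)!\,\ch_i(v)$, push (7) forward to $\PP^\rho\times\cJ$, and take
the part of weight $N$. The result is
$$
(-d)^N\,\xi^l\sum_{k}\frac{(-\xi)^k}{k!}\;h_{k,N-2k}(p_1,p_2,\dots)=0 .
$$
The coefficient of $\xi^\rho$ shows that $h_{r,j}(p_1,p_2,\dots)=0$ for $2r+j>e-\rho+r$.
This is the Fourier transform of (1).
\end{proof}

We turn to the family of Theorem \ref{Cusp}. Give $x$ and $y$ the weights $n$ and $m$. Let
$S\supset\CC^2$ be the minimal toric resolution of the weighted plane $\PP(1,n,m)$, and $L$
the pull back of $\cO(mn)$. Then $L^2=mn$ and $K_S\cdot L=-(m+n+1)$. Let $\Lambda\subset|L|$
consist of the curves in whose equation both $x^m$ and $y^n$ occur. Such a curve meets
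$S\setminus\CC^2$ transversally in a single point $\infty$, so it is integral. As $m$ and
$n$ are coprime, some one-parameter subgroup of the torus acts with weight one on the
ratio of these two coefficients. It gives decompositions
$$
\Lambda=\GG_m\times B,\qquad M_\Lambda=\GG_m\times\bJ,\qquad Q_\Lambda=\GG_m\times Q_B,
$$
where for $Q$ we take $\kappa=2$ and $u$ the origin. By Lemma \ref{Diag}, $\bJ$ is smooth of
dimension $mn$ and $Q_B$ is irreducible of dimension $mn-4$.

We normalize $\FF$ so that it is trivial along $\infty$. The group $K(S)$ is generated by
$\cO_S$ and the structure sheaves of the toric curves and fixed points outside $\CC^2$. For
all these generators $E$ except $\cO_S$ the class $R\Gamma(\FF\otimes E)$ is trivial.
So (6) takes the form
$$
\FF=F_0\boxtimes1+\CC_{\rm pt}\boxtimes(R\Gamma(\FF)-1)\qquad\text{in } K(S\times\bJ),
\eqno(8)
$$
where $F_0$ is any one member of the family. Put $\bar p_k=\ch_k\,R\Gamma(\FF)$. By Lemma
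\ref{Diag} these classes generate $CH(\bJ)$, as one expects from \cite{OY}. Together with
the Chern classes of $V$ they also generate $CH_*(Q_B)$.

\begin{proposition}\label{Boundary}
Every cycle on $\bJ$ that is supported over the singular curves is zero in $CH(\bJ)$.
\end{proposition}

\begin{proof}
We cover this locus by a variety whose Chow groups we know. Over $S\times\bJ$ form the bundle
of pairs consisting of a line $\cL_1\subset\cE_1$ and a rank one quotient $\cE_0\to\cL_0$.
Denote the inclusion and the projection by $v$ and $w$. Let $T$ be the subscheme defined
successively by
$$
Av=0,\qquad wA=0,\qquad w\,(dA)\,v=0,
$$
the derivative being taken along $S$. These are sections of $\cE_0\otimes\cL_1^{-1}$, of
$(\cE_1/\cL_1)^\vee\otimes\cL_0$ and of $\Omega_S\otimes\cL_1^{-1}\otimes\cL_0$, each defined
on the zero scheme of the preceding ones. They amount to $2\ell+1$ equations on a
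smooth variety of dimension $mn+2\ell$.

Where $A$ has corank one, $w\,(dA)\,v$ is a non-zero multiple of $d(\det A)$. Where $A$ has
corank $c\geq2$ the curve is singular, and two bilinear equations on
$\PP^{c-1}\times\PP^{c-1}$ always have a solution. So the image of the proper map $T\to\bJ$
is exactly the union of the fibres over singular curves. It suffices to show that
$CH_*(T)\to CH(\bJ)$ is zero.

A point of $T$ lies over a pair $(u,F)$ with $u\in\CC^2$. A solution $w$ of $wA=0$ is the
same as a subsheaf $F'\subset F$ with quotient $\CC_u$. Since
$\Ext^1(\CC_u,F)=\ker A(u)$, a solution $v$ of $Av=0$ is the same as a pure sheaf
$F''\supset F$ with quotient $\CC_u$. Explicitly, extend $v$ to a local section and write
$Av=xb_1+yb_2$ in coordinates centred at $u$. Then $F''$ is obtained by adjoining to $F$ an
element $\epsilon$ with $x\epsilon=b_2$ and $y\epsilon=-b_1$. The third equation reads
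$w(b_1)=w(b_2)=0$, so it says that $F''/F'\cong\CC_u^2$.

Translations of $\CC^2$ act on our family of curves. Moving $u$ to the origin, we obtain from
$F''(-\infty)$ and its quotient $F''/F'$ a point of $Q_B$, and from $F/F'$ a line in $V$. This
defines a bijective morphism
$$
T_{\rm red}\longrightarrow\CC^2\times\PP(V),
$$
which is proper because $T$ is proper over $B$. It therefore induces an isomorphism on Chow
groups. The tautological line pulls back to $\cL_0$, and in $K$-theory $V$ and
$R\Gamma(\FF)$ pull back to $\cL_0+\cL_1$ and $R\Gamma(\FF)+\cL_1-1$. We conclude that $T$ is
irreducible of the expected dimension $mn-1$, and that $CH_*(T)$ is generated over
$CH(\bJ)$ by the classes $\xi^a\eta^b\cap[T]$, where now $\xi=c_1(\cL_1)$ and
$\eta=c_1(\cL_0)$.

It remains to push these classes forward, which we do by a residue computation of the kind
used for Hecke correspondences in \cite{Neg}. Let $\alpha_i$ be the monic polynomial whose
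roots are the Chern roots of $\cE_i$. As $T$ has the expected dimension, its class is the
product of three top Chern classes:
$$
[T]=\pm\,\alpha_0(\xi)\cdot\frac{\alpha_1(\eta)-\alpha_1(\xi)}{\eta-\xi}\cdot
\bigl((\eta-\xi)^2+K_S\,(\eta-\xi)+c_2(S)\bigr).
$$
To push a polynomial in $\xi$ and $\eta$ forward to $S\times\bJ$, one divides it by
$\alpha_1(\xi)\alpha_0(\eta)$, expands in descending powers, and takes the coefficient of
$\xi^{-1}\eta^{-1}$, up to sign. Expand $1/(\eta-\xi)$ as $\sum_{i\geq0}\xi^i\eta^{-i-1}$. The
summand $-\alpha_1(\xi)$ then contributes no negative powers of $\xi$ and can be dropped. So the
push forward of $\xi^a\eta^b\cap[T]$ is, up to sign, the coefficient of
$\xi^{-1}\eta^{-1}$ in
$$
\xi^a\eta^b\;\frac{\gamma(\xi)}{\gamma(\eta)}\,
\Bigl(\eta-\xi+K_S+\frac{c_2(S)}{\eta-\xi}\Bigr),\eqno(9)
$$
where $\gamma(\xi)=\alpha_0(\xi)/\alpha_1(\xi)=\sum_ic_i(\FF)(-\xi)^{-i}$. By (8) we have
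$\gamma=\gamma_0+[{\rm pt}]\,\gamma_1$. Here $\gamma_1$ has coefficients in $CH(\bJ)$, while
$\gamma_0$ has coefficients in $CH(S)$ and is congruent to $1$ modulo classes of positive
codimension. Such classes annihilate $[{\rm pt}]$. Hence (9) is the sum of a series with
coefficients in $CH(S)$ and of
$$
[{\rm pt}]\;\xi^a\eta^b\,(\eta-\xi)\bigl(\gamma_1(\xi)-\gamma_1(\eta)\bigr).
$$
The latter has no term in which both exponents are negative. So our class on $S\times\bJ$ is
a pull back from $S$, and its image in $CH(\bJ)$ is a multiple of the fundamental class. As
it has positive codimension, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Cusp}]
The left arrow is bijective by Proposition \ref{Boundary} and the localization sequence. The
action $(x,y)\mapsto(t^nx,t^my)$ of $\GG_m$ contracts $B$ to the curve $y^n=x^m$. Since $\bJ$
is proper over $B$, we get $H^*(\bJ,\QQ)=H^*(\overline J_0,\QQ)$, and every point of $\bJ$ has a
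limit in $\overline J_0$. The fixed points correspond to the graded fractional ideals of
$\CC[t^m,t^n]$ up to shift. There are $\frac1{m+n}\binom{m+n}n$ of them; see \cite{B4} or
\cite[\S2.3]{OY}. By the theorem of Bia{\l}ynicki-Birula \cite{BB}, the smooth quasi-projective
variety $\bJ$ is paved by that many affine spaces. So the cycle map
$CH(\bJ)\to H^*(\bJ,\QQ)$ is an isomorphism between spaces of this dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $(m,n)=(d,d-1)$. The closure in $\PP^2$ of a curve of $B$ has degree $d$. It meets the
line at infinity only at $(0:1:0)$, where it is smooth. So the smooth members of $B$ form a
subfamily of $\cC\to U$, on which $o$ is the class of $\infty$. Twisting by $-g\infty$ gives a
map $\cJ^\circ\to\cJ$. By (3) the normalized universal line bundle has first Chern class
$\Pi+g\,o$. Grothendieck--Riemann--Roch then shows that $p_k$ pulls back to $\bar p_k$. Hence
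$CH(\cJ)\to CH(\cJ^\circ)$ is surjective. Propositions \ref{Bound} and \ref{Onto} and
Theorem \ref{Cusp} now give
$$
\frac1{n+1}\binom{2n}n\;\geq\;\dim R/I_d\;\geq\;\dim CH(\cJ)\;\geq\;
\frac1{2n+1}\binom{2n+1}n .
$$
The two ends are equal. So $R/I_d\to CH(\cJ)$ is an isomorphism, and the bound of Proposition
\ref{Bound} is attained in every bidegree. Since bidegree $(r,j)$ maps to
$CH^{g-r}_{(j)}(\cJ)$, this is the stated formula.
\end{proof}

\begin{remark}
For $d=4,5$ the formula shows that $\bigoplus_iCH^i_{(j)}(\cJ)$ vanishes for $j>d-3$ and is
otherwise irreducible under the $\mathfrak{sl}_2$ generated by intersection with $\theta$ and
Pontryagin product with $C_{(0)}$. On the very general plane curve $C_{(d-3)}$ is not
algebraically trivial \cite{Voi}, and $\theta\cdot(C_{(1)}\ast C_{(1)})=-6\,C_{(2)}$. So for
these degrees $CH(\cJ)$ maps isomorphically onto the tautological ring of that curve modulo
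algebraic equivalence.
\end{remark}

\section{Appendix}

\subsection{The punctual Hilbert scheme}
Let $Z\subset{\rm Hilb}^n(\CC^2)$ be the reduced scheme of subschemes of length $n$ supported
at the origin. Let $\cO(1)$ be the line bundle whose fibre at an ideal $\mathfrak a$ is
$\bigwedge^n\CC[x,y]/\mathfrak a$. We use three known facts.
\begin{itemize}
\item[(i)] $Z$ is irreducible of dimension $n-1$ \cite{Bri} and Cohen--Macaulay \cite{H1}.
\item[(ii)] Graded by the degrees in $y$ and $x$, the space $H^0(Z,\cO(1))$ has Hilbert series
$\Cat_n(q,t)$ and dimension $\frac1{n+1}\binom{2n}n$ \cite{H1,H2}.
\item[(iii)] The ideals of order $\nu$ with a given Hilbert function $(t_i)$ form an
irreducible stratum of dimension $n-\sum_{i\geq\nu}e_i(e_i+1)/2$, where
$e_i=t_{i-1}-t_i\geq0$ \cite{Bri,Iar}.
\end{itemize}
As $\sum_{i\geq\nu} e_i=\nu$, the open stratum consists of the curvilinear schemes. The strata of
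codimension one are those of the ideals
$$
\mathfrak a_{a,b}=\bigl(xy,\;x^a+(-1)^ny^b\bigr),\qquad a+b=n,\quad 2\leq a\leq b .
$$
The scheme $Z$ is not normal along these, so we need its precise local structure.

For $u=(x_0,y_0)$ with $x_0y_0\neq0$, let $\zeta_u\in Z$ be the subscheme of length $n$ of the
hyperbola $(x+x_0)(y+y_0)=x_0y_0$. Let $\mathfrak h$ be the Lie algebra of polynomial
Hamiltonian vector fields vanishing at the origin. Their flows act on $Z$ and on $\cO(1)$.

\begin{lemma}\label{Slice}
Let $\Sigma$ be the curve $x_0^a=y_0^b$. The map $u\mapsto\zeta_u$ extends to a morphism
$\Sigma\to Z$ sending $0$ to $\mathfrak a_{a,b}$. For a suitable finite-dimensional subspace
$\mathfrak h_0\subset\mathfrak h$, the analytic map
$$
\mathfrak h_0\times\Sigma\longrightarrow Z,\qquad (v,u)\mapsto\exp(v)\,\zeta_u,
$$
is smooth at $(0,0)$.
\end{lemma}

\begin{proof}
Let $N\cong\CC^n$ be the family of subschemes of length $n$ with equations
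$$
xy=\varepsilon,\qquad
x^a+(-1)^ny^b+\sum_{i=0}^{a-1}\beta_ix^i+\sum_{i=1}^{b-1}\beta_i'y^i=0 .
$$
The tangent space of ${\rm Hilb}^n(\CC^2)$ at $\mathfrak a=\mathfrak a_{a,b}$ is
$(\CC[x,y]/\mathfrak a)^2$, the space of variations of the two equations. Polynomial vector
fields and $\varepsilon$ vary the first equation arbitrarily. The field
$x\partial_x-y\partial_y$ fixes the first and changes the second by $nx^a$ modulo
$\mathfrak a$, and the $\beta_i,\beta_i'$ supply the rest of $\CC[x,y]/\mathfrak a$. Next, the
field $E=bx\partial_x+ay\partial_y$ preserves $\mathfrak a$, and ${\rm div}(fE)=E(f)+nf$ runs
through all polynomials. So every vector field acts at $\mathfrak a$ like a Hamiltonian one.
It follows that for $\mathfrak h_0$ large the map
$$
\mathfrak h_0\times\CC^2\times N\longrightarrow{\rm Hilb}^n(\CC^2),\qquad
(v,u,\zeta)\mapsto\exp(v)(\zeta-u),
$$
is a submersion at the origin. The preimage of $Z$ is then reduced. It equals
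$\mathfrak h_0\times\Sigma'$, where $\Sigma'$ is the reduced space of pairs $(u,\zeta)$ with
$\zeta$ supported at $u=(x_0,y_0)$.

We determine $\Sigma'$. If $\varepsilon\neq0$, the second equation must restrict to
$x^{-b}(x-x_0)^n$ on the hyperbola $xy=x_0y_0$. The coefficient of $x^{-b}$ gives
$x_0^a=y_0^b$, and the equations of $\zeta$ are then
$$
xy=x_0y_0,\qquad
\sum_{i=0}^a\binom ni(-x_0)^ix^{a-i}+\sum_{i=1}^b(-1)^{a+i}\binom n{a+i}y_0^{b-i}y^i=0 .
$$
If $\varepsilon=0$, then $\zeta$ meets both axes. So $u=0$ and all $\beta_i,\beta_i'$ vanish, in
agreement with the same equations. Their coefficients are polynomials in $u$, so the
projection $\Sigma'\to\Sigma$ is an isomorphism.
\end{proof}

\subsection{The relations as conditions of regularity}
Polishchuk \cite{Pol} observed that $D$ and the multiplications by the $z_j$ give an action of
$\mathfrak h$, and he suggested a connection with Hilbert schemes of the plane. An action of
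Hamiltonian vector fields on diagonal harmonics is studied by Gorsky and Mellit \cite{GM}.
We use the action of $\mathfrak h$ to compare $R/I_d$ with $Z$. Recall that $n=d-1$ and
$g=\binom n2$.

\begin{proposition}\label{Bound}
The complex dual of $R/I_d$ embeds in $H^0(Z,\cO(1))$. The part of $R/I_d$ of bidegree $(r,j)$
has dimension at most the coefficient of $q^rt^{g-r-j}$ in $\Cat_n(q,t)$.
\end{proposition}

\begin{proof}
The case $a=r=1$ of (1) gives $z_j\in I_d$ for $j\geq n-1$, so $R/I_d$ is finite-dimensional.
Let $Z^\circ\cong\CC^{n-1}$ be the open subset of $Z$ formed by the ideals
$$
\bigl(x^n,\;y-f(x)\bigr),\qquad f(x)=\sum_{j=0}^{n-2}c_j\,\frac{x^{j+1}}{(j+1)!}.
$$
To a linear form $\phi:R/I_d\to\CC$ we attach the section
$$
\tau_\phi=\phi\Bigl(\exp\sum_jc_jz_j\Bigr)\cdot1\wedge x\wedge\dots\wedge x^{n-1}
$$
of $\cO(1)$ over $Z^\circ$. The map $\phi\mapsto\tau_\phi$ is injective. If $\phi$ is
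concentrated in bidegree $(r,j)$, then $\tau_\phi$ has degree $r$ in $y$ and $g-r-j$ in $x$. By
(ii) it suffices to show that $\tau_\phi$ extends to $Z$.

Let $W$ be the space of all $\tau_\phi$. Composing $\phi$ with multiplication by $z_j$
differentiates $\tau_\phi$ with respect to $c_j$. This is the Lie derivative along
$x^{j+1}\partial_y/(j+1)!$. Under the flow of $y\partial_x$ the function $f$ has velocity
$-ff'$, that is,
$$
\dot c_j=-\frac12\sum_{a+b=j}\binom{a+b+2}{a+1}c_ac_b ,
$$
while the Lie derivative of $1\wedge x\wedge\dots\wedge x^{n-1}$ is $\binom n2c_0$ times this
section. Since $g=\binom n2$, the Lie derivative of $\tau_\phi$ along $y\partial_x$ is
$\tau_{\phi\circ D}$. The fields $x^{j+1}\partial_y$ and $y\partial_x$ generate $\mathfrak h$. So
$W$ is a finite-dimensional space of rational sections stable under $\mathfrak h$, and hence
under the flows of its elements. The ${\rm SL}_2$-translates of $Z^\circ$ cover the curvilinear
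stratum, so the sections in $W$ are regular there.

We now evaluate $\tau_\phi$ on the hyperbolas. At $\zeta_u$ we have
$c_j=(j+1)!\,y_0\,(-x_0)^{-j-1}$, and the polynomials $h_{r,j}$ appear:
$$
\tau_\phi(\zeta_u)=\sum_{r,j}\frac{(-1)^{r+j}}{r!}\,\phi(h_{r,j})\;y_0^r\,x_0^{s-g}\cdot
1\wedge x\wedge\dots\wedge x^{n-1},\qquad s=g-r-j.\eqno(10)
$$
Put $X=x+x_0$, $Y=y+y_0$ and, for $0\leq i\leq n-1$,
$$
w_i=Y^i\wedge\dots\wedge Y\wedge1\wedge X\wedge\dots\wedge X^{n-1-i}.
$$
On $\zeta_u$ we have $Y=x_0y_0X^{-1}$, and multiplication by $X$ has determinant $x_0^n$. Using
$\binom{n-i}2=g-in+\binom{i+1}2$ we get
$$
w_i(\zeta_u)=y_0^{\binom{i+1}2}\,x_0^{\binom{n-i}2-g}\cdot
1\wedge x\wedge\dots\wedge x^{n-1}.\eqno(11)
$$

We claim that whenever $\phi(h_{r,j})\neq0$ there is an $i$ with
$$
r\geq\binom{i+1}2\qquad\text{and}\qquad s\geq\binom{n-i}2 .\eqno(12)
$$
If $r=0$, then $j=0$ and we take $i=0$. If $r\geq g$, then $(r,j)=(g,0)$ and we take $i=n-1$.
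Otherwise $\binom{i+1}2\leq r\leq\binom{i+2}2-1=\rho_i$ for some $1\leq i\leq d-3$. Then (1)
forces $j\leq id-\rho_i-r$, that is, $s\geq g-id+\rho_i=\binom{n-i}2$.

By (10), (11) and (12), $\tau_\phi(\zeta_u)$ is a combination of the $w_i$ with coefficients in
$\CC[x_0,y_0]$. The $w_i$ are regular sections of the pull back of $\cO(1)$ to each of the
curves $\Sigma$ of Lemma \ref{Slice}. So every element of $W$ pulls back to a regular section
on $\Sigma$. Since $\exp(v)$ acts on $W$ by a matrix that depends holomorphically on $v$, its
pull back to $\mathfrak h_0\times\Sigma$ is holomorphic as well. By the smoothness in Lemma
\ref{Slice}, every element of $W$ is regular at $\mathfrak a_{a,b}$, and by (iii) it is regular
outside a subset of codimension two. As $Z$ is Cohen--Macaulay, it extends to $Z$.
\end{proof}

\begin{remark}
By Theorem \ref{Main} the embedding is an isomorphism, so $CH(\cJ)\otimes\CC$ is dual to
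$H^0(Z,\cO(1))$. Each $w_i$ is a combination of global sections with coefficients in
$\CC[x_0,y_0]$. So by (12) the monomial in (11) must occur in (10) for some $\phi$. In other words,
$h_{r,j}$ is not a relation when both inequalities in (12) are equalities: the range (1) cannot be
extended at any of its corners.
\end{remark}

\end{document}
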